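\documentclass{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\title{Symmetry or diffusion near higher rank locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G\backslash G/K$ be a compact irreducible locally symmetric space of non-compact type and rank at least two. We prove that every Riemannian metric near the symmetric one is either locally symmetric or exhibits Arnold diffusion. In the second case, along all geodesics outside a set of small measure, the former first integrals change by an amount independent of the size of the perturbation. It follows that the commuting differential operators behind the higher rank quantum-classical correspondence survive no non-trivial small change of the metric. The proof rests on a lower bound for the variance of the drift which holds uniformly over the representations in $L^2(\G\backslash G)$.
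\end{abstract}

\maketitle

\section{Introduction}

The quantum-classical correspondence of Hilgert, Weich and Wolf \cite{HWW} links two structures on a locally symmetric space of rank $n$. One is a system of $n$ commuting differential operators. The other consists of their symbols, $n$ commuting first integrals which generate the Weyl chamber flow. For $n=1$ these are the Laplacian and the geodesic flow. Both survive a small change of the metric, and so does the band structure of the resonances \cite{FT}. For $n\ge2$ one would like to know whether a theory in variable curvature exists as well and, if the integrals are lost, what the geodesics do instead.

A generic metric has no non-trivial polynomial integrals \cite{KM}, and a drift of order one, known as Arnold diffusion \cite{Arn}, is generic in several classes of Hamiltonian systems. Statements of this kind leave room for exceptional perturbations. We show that near a higher rank locally symmetric metric the only exceptions are the obvious ones.

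Throughout, $G$ is a connected semisimple Lie group with trivial center, without compact factors and of real rank $n\ge2$, and $\G\le G$ is an irreducible torsion-free cocompact lattice. We equip $Y=\G\backslash G/K$ with a metric $g_0$ coming from a $G$-invariant metric on $G/K$. Each $v\in TY$ is conjugate to a unique element $\mu(v)$ of the closed Weyl chamber $\overline{\mf a_+}$. We call $\mu(v)$ the \emph{momentum} and $\vartheta(v)=\mu(v)/|\mu(v)|$ the \emph{direction} of $v$. The geodesic flow of $g_0$ preserves $\mu$, and the regular level sets of $\mu$ are copies of the phase space $\G\backslash G/M$ of the Weyl chamber flow.

Below, $\varphi_t$ is the geodesic flow of a smooth metric $g$ on $Y$. Neighborhoods of $g_0$ refer to the $C^k$-topology, with $k$ depending only on $G$. Our first result is that most geodesics of every non-trivial perturbation diffuse.

\begin{theorem}\label{thm:diffusion}
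For each $\eps>0$ there are $r>0$ and a neighborhood $\mc V$ of $g_0$ with the following property. If $g\in\mc V$ is not locally symmetric, then the $g$-unit vectors $v$ with
\[
\sup_{t\ge0}|\vartheta(\varphi_tv)-\vartheta(v)|\ge r
\]
form a set of normalized Liouville measure at least $1-\eps$.
\end{theorem}

The number $r$ does not shrink as $g$ approaches the locally symmetric metrics. Our second result says that a single additional classical or quantum integral forces symmetry.

\begin{theorem}\label{thm:integrals}
For each $m$ there is a neighborhood $\mc V$ of $g_0$ with the following property. If $g\in\mc V$ is not locally symmetric, then
\begin{enumerate}
\item every smooth first integral of $\varphi_t$ which is a polynomial of degree at most $m$ on the fibers of $TY$ is a polynomial in $g(v,v)$;
\item every differential operator of order at most $m$ commuting with $\Delta_g$ is a polynomial in $\Delta_g$.
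\end{enumerate}
\end{theorem}

Both theorems come from a linear estimate. A symmetric $2$-tensor $h$ on $Y$ has components $h(U,V)$, which are functions on $\G\backslash G$ indexed by $U,V\in\mf p=T_{eK}(G/K)$. We call $h$ \emph{reduced} if it is divergence free and its components have mean zero. Up to a diffeomorphism, every metric near $g_0$ is the sum of an invariant metric and a reduced tensor. Let $X_Z$ be the left invariant vector field given by $Z\in\mf g$. Along a geodesic of momentum $H$, the $H'$-component of the momentum changes at the rate $\frac12X_{H'}h(H,H)$, up to a total derivative and terms of second order. We measure such a function $u$ by its \emph{variance}
\[
V_H(u)=\int_\R\int_{\G\backslash G}u(xe^{tH})\overline{u(x)}\,dx\,dt .
\]
Let $S$ be the set of unit vectors in $\mf a_+$, with normalized surface measure $\sigma$. Put $d=\dim Y$ and write $\|\cdot\|_s$ for the Sobolev norm of order $s$.

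\begin{theorem}\label{thm:variance}
For each $\eps>0$ there are $r\in(0,\frac14]$ and $c>0$ with the following property. For every reduced $C^2$-tensor $h$ there is a compact set $\Omega_h\subset S$ with $\sigma(\Omega_h)\ge1-\eps$, at distance at least $2r$ from the walls, such that
\[
V_H\big(X_{H'}h(H,H)\big)\ge c\,\|h\|^2_{-n-d}
\]
for all $H,H'\in\mf a$ with $\dist(H,\Omega_h)\le r$, $|H'|=1$ and $|\ip H{H'}|\le\frac12$.
\end{theorem}

Theorem~\ref{thm:main} is more precise than Theorem~\ref{thm:diffusion}. It provides geodesics which follow any itinerary in a region of fixed size, in almost optimal time. Our results are local in the metric, and we do not know whether $\mc V$ in Theorem~\ref{thm:integrals} can be chosen independently of $m$. The drift cannot in general cross the whole chamber (Remark~\ref{rem:barrier}).

\medskip
\textbf{Methods and related results:}

We prove Theorem~\ref{thm:variance} one representation at a time. For a fixed representation, analytic continuation spreads the vanishing of the variance from a set of directions to all directions. This is a form of the higher rank argument of Katok and Spatzier \cite{KS94}. We then use the method of Guillemin and Kazhdan \cite{GK} in the version of Paternain, Salo and Uhlmann \cite{PSU}. At high frequency we compute the variance asymptotically, by an integration by parts which is uniform in time. For the non-linear problem we use Ebin's slice \cite{Ebi} and interpolation, an idea taken from work on boundary and marked length spectrum rigidity \cite{CDS,GL}.

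Drift driven by hyperbolic fast motion goes back to Mather's problem on forced geodesic flows \cite{BT,DLS}. The closest results known to us are the following. Br\"annstr\"om and Gelfreich \cite{BG} steer slow variables by switching between hyperbolic periodic orbits. Gelfreich and Turaev \cite{GT} construct drifting orbits for generic perturbations of a priori chaotic maps. Dolgopyat \cite{Dol} and Dolgopyat and Liverani \cite{DL} obtain diffusion limits when a fixed coupling is multiplied by a parameter tending to zero; our unstable discs are modeled on their standard pairs. In these works the admissible size of the perturbation depends on its shape, or the perturbation is generic. Here we treat a full neighborhood of $g_0$, which is why the uniformity in Theorem~\ref{thm:variance} is needed. The passage from one orbit to almost all orbits uses a distortion argument in the spirit of \cite{BR,AAPP}.

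Theorem~\ref{thm:integrals} is an analogue of the local form of Birkhoff's conjecture on billiards proved in \cite{ADK}. The rigidity theorem of Gromov and Eberlein \cite{BGS} assumes non-positive curvature, and that of Katok and Spatzier \cite{KS97} assumes that the whole $\R^n$-action persists. Neither is assumed here.

\section{Preliminaries}

\subsection{Semisimple Lie groups and the geodesic flow}
Let $\mf g=\mf k\oplus\mf p$ be the Cartan decomposition, with involution $\theta$. We rescale the Killing form on each simple ideal so that it induces $g_0$, and twist it by $\theta$ to obtain an inner product on $\mf g$. Let $\mf a\subset\mf p$ be maximal abelian, with roots $\Sigma\supset\Sigma^+$, root spaces $\mf g_\alpha$ of dimension $m_\alpha$, Weyl group $W$ and $M=Z_K(\mf a)$. Then $\mf g=\mf n_-\oplus\mf q$, where $\mf n_-=\bigoplus_{\alpha\in\Sigma^+}\mf g_{-\alpha}$ and $\mf q=\mf m\oplus\mf a\oplus\mf n$. We abbreviate $\Ad(k)Z$ by $kZ$ and fix an orthonormal basis $Z_1,\dots,Z_d$ of $\mf p$. Note that $d\ge4$.

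We have $TY=\G\backslash G\times_K\mf p$. The map $(x,H)\mapsto[x,H]$ makes $\G\backslash G\times\mf a_+$ a principal $M$-bundle over the set of regular vectors, and the geodesic flow of $g_0$ lifts to $(x,H)\mapsto(xe^{tH},H)$. The Liouville measure on the unit tangent bundle $SY$ of $g_0$ is the image of a multiple of
\begin{equation}\label{eq:liouville}
\prod_{\alpha\in\Sigma^+}\alpha(H)^{m_\alpha}\,dx\,d\sigma(H),
\end{equation}
where $dx$ is the Haar probability measure. The \emph{invariant metrics} on $Y$ arise from $g_0$ by rescaling the simple factors. They share one Levi-Civita connection $\nabla$.

\subsection{Decay of correlations}
Let $R$ be the right regular representation on the space $L^2_0(\G\backslash G)$ of functions of mean zero. Let $\mc H_m$ be the subspace of vectors whose $K$-types occur in $\bigoplus_{j\le m}\mf p_{\mathbb C}^{\otimes j}$. For $Z\in\mf k$ the operator $X_Z$ is bounded on $\mc H_m$. For $Z\in\mf p$ it maps smooth vectors in $\mc H_m$ into $\mc H_{m+1}$.

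Since $\G$ is irreducible, $R$ has a strong spectral gap: there is $p<\infty$ such that each irreducible constituent has a dense set of vectors with matrix coefficients in $L^p(G)$ (see the introduction of \cite{KeS}). By \cite{CHH} there is then $\kappa>0$ with
\begin{equation}\label{eq:decay}
|\ip{R(e^Z)u}{v}|\le C_me^{-\kappa|Z|}\|u\|\|v\|,\qquad Z\in\mf a,\quad u,v\in\mc H_m .
\end{equation}
Summing over $K$-types gives the same bound for smooth $u,v\in L^2_0$, with Sobolev norms on the right \cite{KS94}.

For $u\in\mc H_m$ and $|H|\ge\frac12$, \eqref{eq:decay} implies
\begin{equation}\label{eq:birkhoff}
\Big\|\int_0^LR(e^{tH})u\,dt\Big\|^2=LV_H(u)+O(\|u\|^2).
\end{equation}
Thus $V_H$ is a positive semidefinite form, and it vanishes on derivatives $X_Hu$. The \emph{spectral density}
\[
\Theta_u(\xi)=(2\pi)^{-n}\int_{\mf a}\ip{R(e^Z)u}{u}e^{-i\ip\xi Z}\,dZ,\qquad\xi\in\mf a,
\]
is non-negative, real analytic and bounded by $C_m\|u\|^2$. For smooth $u\in\mc H_m$ and $Z\in\mf a$ we have
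\begin{equation}\label{eq:density}
\Theta_{X_Zu}(\xi)=\ip\xi Z^2\Theta_u(\xi),\qquad V_H(u)=\frac{2\pi}{|H|}\int_{\mf a\cap H^\perp}\Theta_u(\xi)\,d\xi .
\end{equation}

\subsection{Isotypic components}
For an irreducible constituent $\pi$ of $R$ let $\mc H_m^\pi$ be the $\pi$-isotypic part of $\mc H_m$. It is finite dimensional and consists of smooth functions. We only need those $\pi$ with $\mc H^\pi_2\ne0$. Put $\tau_\pi=(1+|c_\pi|)^{1/2}$, where $c_\pi$ is the Casimir eigenvalue. The Casimir operator of $K$ is bounded on $\mc H_m$ and $-\sum X_{Z_i}^2\ge0$. Hence
\begin{equation}\label{eq:casimir}
-\sum_iX_{Z_i}^2=\tau_\pi^2+O_m(1)\quad\text{on }\mc H^\pi_m .
\end{equation}
By Weyl's law, $O(t^d)$ of these representations have $\tau_\pi\le t$.

\subsection{Symmetric tensors}
A symmetric $2$-tensor $h$ is a $K$-equivariant function $\G\backslash G\to S^2\mf p^*$. Its covariant derivative has components $X_Zh(U,V)$, and it is divergence free if $\sum_iX_{Z_i}h(Z_i,U)=0$ for all $U$. We also write $h(q)$ for $q\in S^2\mf p$. Let $\mc E^\pi$ be the space of complex divergence free tensors with components in $\mc H^\pi_2$. A reduced tensor is an orthogonal sum $h=\sum h_\pi$ with $h_\pi\in\mc E^\pi$, and $\|h\|_s^2\asymp\sum\tau_\pi^{2s}\|h_\pi\|^2$.

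Functions on $SY$ are $K$-invariant functions $w(x,v)$ of $x\in\G\backslash G$ and a unit vector $v\in\mf p$. The geodesic vector field is $\mc X=\sum_i\ip v{Z_i}X_{Z_i}$, with $X_{Z_i}$ acting on $x$. Let $w=\sum w_m$ be the expansion into spherical harmonics in $v$. Then $\mc X=\mc X_++\mc X_-$, where $\mc X_\pm$ changes the degree by $\pm1$. On a closed manifold of non-positive curvature and dimension at least $4$, the Pestov identity gives
\begin{equation}\label{eq:beurling}
\|\mc X_-w_m\|\le\|\mc X_+w_m\|,\qquad m\ge1,
\end{equation}
see \cite[Section~5]{PSU}. By density this holds when $w_m$ has one derivative in $L^2$.

\subsection{Reduction of a perturbation}

\begin{lemma}[{cf.\ \cite{Ebi}}]\label{la:slice}
Let $\ell\ge3$. For $g$ sufficiently $C^{\ell+4}$-close to $g_0$ there are a diffeomorphism $\psi$, an invariant metric $g_1$ and a reduced tensor $h$ with $\psi^*g=g_1+h$. As $g\to g_0$ we have $g_1\to g_0$, $h\to0$ in $C^\ell$ and $\psi\to\mathrm{id}$ in $C^{\ell+1}$.
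\end{lemma}

\begin{proof}
For a vector field $V$ put $\psi_V(y)=\exp_yV(y)$. Near $(0,g_0)$ the map $(V,g)\mapsto\operatorname{div}_{g_0}\psi_V^*g$ is $C^1$ from $C^{\ell+1,1/2}\times C^{\ell+4}$ to $C^{\ell-1,1/2}$. Its derivative in $V$ at $(0,g_0)$ is $V\mapsto\operatorname{div}_{g_0}\mc L_Vg_0$. This operator is elliptic and self-adjoint. Its kernel consists of Killing fields, so it is trivial because the Ricci curvature is negative. The implicit function theorem yields $\psi$ with $\psi^*g$ divergence free. Let $g_1$ be the mean of $\psi^*g$ over $\G\backslash G$. It is invariant, hence parallel, and $h=\psi^*g-g_1$ is reduced.
\end{proof}

\section{Variance of the drift}

We first study the variance of $F_H=h(H,H)$ for $h\in\mc E^\pi$.

\subsection{A fixed representation}

\begin{proposition}\label{prop:fixed}
If $0\ne h\in\mc E^\pi$, then $V_H(F_H)>0$ for almost every $H\in S$.
\end{proposition}

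\begin{proof}
Suppose that $V_H(F_H)=0$ on a set of positive measure. The function $\Theta_{F_H}(\xi)$ is real analytic on the manifold $\{(H,\xi)\in\mf a^2: |H|=1,\ \xi\perp H\}$, which is connected because $n\ge2$. By \eqref{eq:density} it vanishes on a set of positive measure, hence everywhere. Therefore
\begin{equation}\label{eq:allzero}
V_H(F_H)=V_H(X_ZF_H)=0\qquad\text{for all }H\in S,\ Z\in\mf a .
\end{equation}

For $H\in S$ and $\eta>0$ put $J^\pm_\eta=\int_0^\infty e^{-\eta t}R(e^{\pm tH})\,dt=(\eta\mp X_H)^{-1}$. If $u\in\mc H_3$, then
\[
\|J^\pm_\eta u\|^2=\frac1{2\eta}\int_\R e^{-\eta|t|}\ip{R(e^{tH})u}u\,dt .
\]
By \eqref{eq:decay} this is $O(\|u\|^2/\eta)$. If $V_H(u)=0$, we may replace $e^{-\eta|t|}$ by $e^{-\eta|t|}-1$, and it is $O(\|u\|^2)$. By \eqref{eq:allzero} and the spectral theorem, $-J^+_\eta F_H$ and $J^-_\eta F_H$ thus converge in $L^2$, as $\eta\to0$, to the same solution $w_H$ of $X_Hw_H=F_H$. Moreover $\|w_H\|\le C$ and $\|X_Zw_H\|\le C|Z|$ for $Z\in\mf a$, uniformly in $H$.

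If $U\in\mf g_{\pm\alpha}$ with $\alpha\in\Sigma^+$, then $X_UJ^\pm_\eta F_H=J^\pm_{\eta+\alpha(H)}X_UF_H$. Consequently
\[
\sum_i\|X_{Z_i}w_H\|^2\le C\sum_{\alpha\in\Sigma^+}\alpha(H)^{-1},
\]
and the right hand side is integrable with respect to \eqref{eq:liouville}. So the $w_H$ define a function $w\in L^2(SY)$ whose derivatives $X_{Z_i}w$ are square integrable and which solves $\mc Xw=h(v,v)$. The $X_{Z_i}$ commute with the expansion into spherical harmonics. Hence $\sum_{m,i}\|X_{Z_i}w_m\|^2<\infty$, and in particular $\|\mc X_+w_m\|\to0$.

The function $h(v,v)$ has components in degrees $0$ and $2$ only. For odd $m\ge3$ we get $\mc X_+w_m=-\mc X_-w_{m+2}$, so $\|\mc X_+w_m\|\le\|\mc X_+w_{m+2}\|$ by \eqref{eq:beurling}. It follows that $\mc X_+w_3=0$, and then $\mc X_-w_3=0$. Thus $h(v,v)=\mc Xw_1$, which says that $h$ is the symmetrized derivative of a one-form. Such a tensor is orthogonal to all divergence free tensors, so $h=0$.
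\end{proof}

\subsection{High frequencies}
Consider unit vectors $h_j\in\mc E^{\pi_j}$ with $\tau=\tau_j:=\tau_{\pi_j}\to\infty$. For $Z\in\mf p$ put $D_Z=-i\tau^{-1}X_Z$. By \eqref{eq:casimir} these symmetric operators are bounded from $\mc H_m^{\pi_j}$ to $\mc H_{m+1}^{\pi_j}$, uniformly in $j$. For a polynomial $P$ on $\mf p$ define $P(D)$ by replacing $\ip\xi Z$ with $D_Z$ and symmetrizing. Since $[\mf p,\mf p]\subset\mf k$, we have on each $\mc H^{\pi_j}_m$
\begin{equation}\label{eq:calculus}
P(D)Q(D)=(PQ)(D)+O(\tau^{-2}),\qquad\sum_iD_{Z_i}^2=1+O(\tau^{-2}).
\end{equation}

\begin{lemma}\label{la:limit}
After passing to a subsequence, there are a unit vector $\lambda\in\overline{\mf a_+}$ and a positive semidefinite Hermitian form $B\ne0$ on $S^2\mf p_{\mathbb C}$, vanishing on $\lambda\cdot\mf p$, such that
\[
\ip{P(D)h_j(q)}{h_j(q)}\to\int_KP(k^{-1}\lambda)\,B(kq)\,dk
\]
for all $P$ and $q$. If $P$ is $K$-invariant, then $P(D)-P(\lambda)\to0$ in operator norm on $\mc H_m^{\pi_j}$, for each $m$.
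\end{lemma}

\begin{proof}
Pass to a subsequence along which all numbers $\ip{P(D)h_j(q)}{h_j(q')}$ converge. By \eqref{eq:calculus} the limits define a positive semidefinite form on the $S^2\mf p_{\mathbb C}$-valued polynomials. The multiplications by the coordinates are commuting symmetric operators for this form, and their squares sum to $1$. By the spectral theorem the limits equal $\int P\,d\nu_{q,q'}$, where $\nu$ is a positive matrix valued measure on the unit sphere of $\mf p$ with total trace $1$. It is $K$-equivariant because the $h_j$ are.

Let $P$ be a homogeneous $G$-invariant polynomial of degree $l$ on $\mf g$. Its symmetrization acts on $\pi_j$ by a scalar. After multiplication by $(-i/\tau)^l$ it equals $P|_{\mf p}(D)+O(\tau^{-1})$ on $\mc H^{\pi_j}_m$, since factors from $\mf k$ are bounded. We may assume that all these rescaled scalars converge. Then each such $P$ is constant on the support of $\nu$.

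These polynomials separate the $K$-orbits in $\mf p$. Indeed, two points of $\overline{\mf a_+}$ on which they agree are conjugate under the complex Weyl group of a Cartan subalgebra containing $\mf a$. Both are dominant for a compatible ordering, so they coincide. Hence $\nu$ is supported on one orbit $K\lambda$, and equivariance gives the stated formula. The equation $\sum_iD_{Z_i}h_j(Z_i,U)=0$ gives $B(\lambda\cdot U)=0$.

Any sequence of unit vectors $u_j\in\mc H^{\pi_j}_m$ has limit measures in the same way, and they are supported on the same orbit. So $\|(P(D)-P(\lambda))u_j\|\to0$ for $K$-invariant $P$, which is the last claim.
\end{proof}

Put $\mf a_\lambda=\{H\in\mf a_+:\ip{w\lambda}H\ne0\text{ for all }w\in W\}$. This is an open cone of full measure in $\mf a_+$.

\begin{proposition}\label{prop:high}
Along this subsequence, $\tau_jV_H(h_j(H,H))$ converges locally uniformly on $\mf a_\lambda$ to a continuous function which is positive at almost every point of $S$.
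\end{proposition}

\begin{proof}
Let $H$ range over a compact subset of $\mf a_\lambda$. Fix an even $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$.

\emph{Step 1: long times.} We claim that for large $j$, unit vectors $u,v\in\mc H^{\pi_j}_2$ and $1\le L\le\tau/2$,
\begin{equation}\label{eq:tail}
\int_0^\infty\big(1-\chi(\tau t/L)\big)\ip{R(e^{tH})u}v\,dt=O\Big(\frac1{\tau L}\Big).
\end{equation}
By Chevalley's theorem there is a $K$-invariant polynomial $P_H$ on $\mf p$ which restricts to $\prod_{w\in W}\ip{w\xi}H$ on $\mf a$. Choose a basis $Y_i=U_i-\theta U_i$ of $\mf p\cap\mf a^\perp$ with $U_i\in\mf g_{\alpha_i}$ and $\alpha_i\in\Sigma^+$. As $\ip\xi H$ divides $P_H|_{\mf a}$, we can write
\[
P_H(\xi)=\ip\xi HQ_0(\xi)+\sum_i\ip\xi{Y_i}Q_i(\xi)
\]
with polynomials whose coefficients are bounded. The operator $P_H(D)$ commutes with $K$ and so preserves $\mc H_m^{\pi_j}$. Since $P_H(\lambda)\neq0$, Lemma~\ref{la:limit} shows that it has a uniformly bounded inverse there for large $j$. By \eqref{eq:calculus}, every $u\in\mc H^{\pi_j}_m$ is therefore of the form
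\begin{equation}\label{eq:divide}
u=D_Hu_0+\sum_iD_{Y_i}u_i+\tau^{-2}u',
\end{equation}
with $u_0,u_i,u'\in\mc H^{\pi_j}_{m+|W|}$ of norm $O(\|u\|)$.

Write $t_*=\min(t,1)$. We say that a function $f$ supported in $[L/\tau,\infty)$ has \emph{order} $l$ if $|f^{(i)}(t)|\le C_i(\tau t_*)^{-l}t_*^{-i}$ for all $i$, with constants independent of $L$, $j$ and $H$. The cutoff in \eqref{eq:tail} has order $0$. Insert \eqref{eq:divide} into $\int f(t)\ip{R(e^{tH})u}v\,dt$, where $f$ has order $l$. In the first term we integrate by parts in $t$. In the terms with $Y_i$ we use
\[
R(e^{tH})X_{Y_i}=\coth(t\alpha_i(H))\,R(e^{tH})X_{K_i}-\frac1{\sinh(t\alpha_i(H))}\,X_{K_i}R(e^{tH}),
\]
where $K_i=U_i+\theta U_i\in\mf k$, so that $X_{K_i}$ is bounded. This produces a bounded number of integrals of the same type, with bounded vectors and functions of order $l+1$. After two such steps, \eqref{eq:decay} bounds the left hand side of \eqref{eq:tail} by $C\int_{L/\tau}^\infty(\tau t_*)^{-2}e^{-\kappa t|H|}dt\le C'/(\tau L)$.

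\emph{Step 2: short times.} Let $H_j\to H$ and $u_j=h_j(H_j,H_j)$. By \eqref{eq:tail} and its complex conjugate,
\[
\tau_jV_{H_j}(u_j)=\int_\R\chi(s/L)\ip{e^{isD_{H_j}}u_j}{u_j}\,ds+O(1/L).
\]
Let $\beta_H$ be the image of the measure $B((kH)^2)\,dk$ under $f_H(k)=\ip\lambda{kH}$. By Lemma~\ref{la:limit}, the moments of the spectral measure of $u_j$ for $D_{H_j}$ converge to those of $\beta_H$. Since $\beta_H$ has compact support, the measures converge weakly. So the integral tends to $\int L\hat\chi(Ly)\,d\beta_H(y)$, where $\hat\chi(y)=\int\chi(s)e^{isy}ds$.

Since $[\mf k,H]=\mf p\cap\mf a^\perp$, the point $k$ is critical for $f_H$ exactly if $k^{-1}\lambda\in\mf a$. The critical values are thus the numbers $\ip{w\lambda}H$, which are non-zero. Hence $\beta_H$ has a density $\varrho_H(y)$ near $y=0$, continuous in $(H,y)$. Letting $L\to\infty$ gives $\tau_jV_{H_j}(u_j)\to2\pi\varrho_H(0)$. This proves locally uniform convergence.

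\emph{Step 3: positivity.} We have $\varrho_H(0)>0$ exactly if $B((kH)^2)>0$ at some zero $k$ of $f_H$. This condition is invariant under scaling of $H$. The function $f_H$ has mean zero on the connected group $K$, so it has zeros. The manifold $\mc O=\{(k,H)\in K\times\mf a_\lambda:f_H(k)=0\}$ therefore projects submersively onto $\mf a_\lambda$. The map $(k,H)\mapsto kH$ is a submersion from $\mc O$ to the hyperplane $\lambda^\perp\subset\mf p$.

Now $S^2\mf p=S^2(\lambda^\perp)\oplus\lambda\cdot\mf p$, the first summand is spanned by squares, and $B\ne0$ vanishes on the second. So $B(v^2)$ is a non-zero polynomial on $\lambda^\perp$. It follows that $B((kH)^2)>0$ almost everywhere on $\mc O$, and hence $\varrho_H(0)>0$ for almost all $H$.
\end{proof}

\subsection{The uniform estimate}

\begin{proof}[Proof of Theorem~\ref{thm:variance}]
We first show that there are $r,c>0$ such that for every $\pi$ and every unit vector $h\in\mc E^\pi$ there is a set $\Omega_h$ as in the theorem with
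\begin{equation}\label{eq:block}
V_H(F_H)\ge c\,\tau_\pi^{-1}\qquad\text{if }\dist(H,\Omega_h)\le r .
\end{equation}
Otherwise choose $h_j\in\mc E^{\pi_j}$ for which this fails with $r=c=1/j$. After passing to a subsequence, either $\pi_j$ is constant and $h_j$ converges, or $\tau_j\to\infty$. By Proposition~\ref{prop:fixed} or~\ref{prop:high} we may assume that $\tau_jV_H(h_j(H,H))$ converges locally uniformly on an open cone to a continuous function which is positive almost everywhere on $S$. Take a compact subset of $S$ of measure at least $1-\eps$ on which the limit is positive. It serves as $\Omega_{h_j}$ for all large $j$, a contradiction. We may take $r\le\frac14$.

Let $H,H'$ be as in the theorem and $\tau=\tau_\pi$. By \eqref{eq:density} and \eqref{eq:casimir} we have $\Theta_{F_H}(\xi)\le C(1+|\xi|/\tau)^{-2n}$. The projection of $H'$ to $H^\perp$ has length at least $\frac12$. So the slab $|\ip\xi{H'}|\le\eta$ contributes at most $C\eta\tau^{n-2}$ to the integral for $V_H(F_H)$ in \eqref{eq:density}. If $\eta$ is a small multiple of $\tau^{1-n}$, this is at most half of the bound \eqref{eq:block}. Hence
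\[
V_H(X_{H'}F_H)\ge\tfrac12\eta^2c\,\tau^{-1}=c'\tau^{1-2n}.
\]

For a general reduced $h\ne0$, choose $\pi$ maximizing $\tau_\pi^{1-2n}\|h_\pi\|^2$, and let $\Omega_h$ be the set attached to $h_\pi/\|h_\pi\|$. The variance is the sum of the variances of the isotypic components, so it is at least $c'$ times this maximum. On the other hand, $\|h\|_{-n-d}^2$ is at most the same maximum times $C\sum_\pi\tau_\pi^{-2d-1}<\infty$.
\end{proof}

\section{The perturbed geodesic flow}\label{sec:flow}

Fix $\eps>0$ and $\gamma\in(0,\frac1{10}]$, and let $r$ be given by Theorem~\ref{thm:variance}. In this section $g=g_1+h$, where $g_1$ is invariant and $h\ne0$ is reduced with $\|h\|_{C^\ell}\le1$. Put
\[
\delta=\|h\|_{C^3},\qquad T=\delta^{-\gamma}.
\]
We always assume that $\delta$ and $|g_1-g_0|$ are sufficiently small. This smallness and all constants depend only on $\G,g_0,\eps,\gamma$ and $\ell$.

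Sobolev embedding and interpolation give $\delta\le C\|h\|_{d+3}\le C'\|h\|_{-n-d}^{1-a}$ with $a=(2d+n+3)/(\ell+n+d)$. We fix $\ell$, depending only on $G$ and $\gamma$, so large that
\begin{equation}\label{eq:interpolation}
\|h\|^2_{-n-d}\ge c\,\delta^{2+\gamma/5}.
\end{equation}

Lift the geodesic vector field of $g$ to $\G\backslash G\times\mf a_+$ by requiring its $\mf m$-component to vanish, and let $\Phi_t$ be the resulting local flow. All momenta below lie in the compact set
\[
\mc K=\{H\in\mf a_+:\tfrac12\le|H|\le2,\ \dist(H,\partial\mf a_+)\ge r/2\},
\]
at a definite distance from its boundary. Over $\mc K$ the lifted field differs from the generator of $(x,H)\mapsto(xe^{tH},H)$ by $O(\delta)$ in $C^2$.

\subsection{The drift equation}
For $H,H'\in\mf a$ with $|H'|=1$ put
\[
b_{H,H'}=\tfrac12X_{H'}h(H,H)-X_Hh(H,H')\in\mc H_3 .
\]
As a function of $(x,H)$ this is $O(\delta)$ in $C^1$.

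\begin{lemma}\label{la:drift}
Along an orbit $(x(t),H(t))$ of $\Phi_t$ we have
\[
\frac d{dt}g_1(H(t),H')=b_{H(t),H'}(x(t))+O(\delta^2).
\]
\end{lemma}

\begin{proof}
Let $v=[x,H]$ and $v'=[x,H']$. Since $g_1$ is parallel, the geodesic equation of $g$ gives $\nabla_tv=O(\delta)$ and
\[
g(\nabla_tv,v')=\tfrac12(\nabla_{v'}h)(v,v)-(\nabla_vh)(v,v')=b_{H,H'}(x).
\]
Moreover $\nabla_tv$ is represented at $x$ by $\dot H+[Z,H]$, where $Z$ is the $\mf k$-component of $x^{-1}\dot x$. The vector $[Z,H]$ is $g_1$-orthogonal to $\mf a$, so $g_1(\nabla_tv,v')=g_1(\dot H,H')$.
\end{proof}

The variance bound yields an unperturbed orbit segment along which the drift is much larger than $\delta$, with a prescribed sign. The function $u$ in the next proof is the usual subaction from ergodic optimization.

\begin{lemma}\label{la:excursion}
Let $\dist(H,\Omega_h)\le r$ and $|\ip H{H'}|\le\frac12$. Then there are $x_*\in\G\backslash G$ and $t_*\in[0,T]$ with
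\[
\int_0^{t_*}b_{H,H'}(x_*e^{sH})\,ds\ge\delta^{1-\gamma/9}.
\]
\end{lemma}

\begin{proof}
Write $b=b_{H,H'}$ and $I_t(x)=\int_0^tb(xe^{sH})\,ds$. Let $E\ge0$ be the maximum of $I_t(x)$ over all $x$ and $0\le t\le T$. Put
\[
u(x)=\sup_{t\ge0}\big(I_t(x)-tE/T\big).
\]
Cutting $[0,t]$ into intervals of length $T$ and a remainder shows that $0\le u\le E$. Let $L=\sqrt T$. By the definition of $u$, the function
\[
f=LE/T+u-u(\cdot\,e^{LH})-I_L
\]
is non-negative, and its mean is $LE/T$. Pair this identity with $I_L$, which has mean zero. We obtain
\[
\|I_L\|^2\le E\|I_L\|+\|I_L\|_\infty\,LE/T\le E\|I_L\|+C\delta E .
\]
Together with \eqref{eq:birkhoff} this gives $\sqrt T\,V_H(b)\le C(E+\delta)^2$. By Theorem~\ref{thm:variance} and \eqref{eq:interpolation}, $V_H(b)=\frac14V_H(X_{H'}h(H,H))\ge\delta^{2+\gamma/4}$. Hence $E+\delta\ge c\,\delta^{1-\gamma/8}$, which implies the claim.
\end{proof}

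This segment can be reached from anywhere in logarithmic time.

\begin{lemma}\label{la:reach}
Let $H\in\mc K$ and $x,x_*\in\G\backslash G$. For every $t\ge C\log(1/\delta)$ there are $U\in\mf n_-$ and $Q\in\mf q$ of norm at most $\delta$ with $xe^Ue^{tH}=x_*e^Q$.
\end{lemma}

\begin{proof}
Apply exponential mixing to bump functions at $x$ and $x_*$. For any fixed $c>0$ this gives $a,a'\in G$ within $c\delta$ of the identity with $xae^{tH}=x_*a'$. Write $a=e^{U_1}e^{Q_1}$ with $U_1\in\mf n_-$ and $Q_1\in\mf q$. Since $\Ad(e^{-tH})$ does not expand $\mf q$, we have $xe^{U_1}e^{tH}=x_*e^Qe^{U_2}$ with $Q\in\mf q$ and $U_2\in\mf n_-$ of norm $O(c\delta)$. Now take $e^U=e^{U_1}\exp(-\Ad(e^{tH})U_2)$ and note that $\Ad(e^{tH})$ contracts $\mf n_-$.
\end{proof}

\subsection{Unstable discs}\label{sec:discs}
We lift submanifolds to $G\times\mf a_+$, whose tangent spaces we identify with $\mf g\oplus\mf a$ by left translation. Fix $t_0\ge1$ such that $\Ad(e^{-t_0H})$ expands $\mf n_-$ by at least $8(1+t_0)$ for all $H\in\mc K$. Up to an error $O(\delta)$ in $C^1$, the differential of $\Phi_{t_0}$ at $(x,H)$ is
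\[
(Z,\zeta)\mapsto\big(\Ad(e^{-t_0H})Z+t_0\zeta,\ \zeta\big).
\]
This linear map preserves $\mf n_-$ and $\mf q\oplus\mf a$, and has norm at most $1+t_0$ on the second space.

A \emph{$u$-manifold} is a $C^1$-submanifold whose tangent space at each point $z$ is the graph of a linear map $A(z)\colon\mf n_-\to\mf q\oplus\mf a$, where $\|A\|\le C_1\delta$ and $A$ is $1$-Lipschitz for the intrinsic distance. The graph transform multiplies the norm and the Lipschitz constant of $A$ by at most $\frac12$ and adds $O(\delta)$ to each. So for a suitable $C_1$, the map $\Phi_{t_0}$ takes $u$-manifolds to $u$-manifolds. On them it expands lengths by at least $2$, and the logarithm of its Jacobian is uniformly bounded and uniformly Lipschitz.

For $z=(x,H)$ we use the chart
\[
\Psi_z(U,Q,\zeta)=(xe^Qe^U,H+\zeta),\qquad U\in\mf n_-,\quad(Q,\zeta)\in\mf q\oplus\mf a\text{ small}.
\]
The sets where $(Q,\zeta)$ is constant are tangent to $\mf n_-$. Hence a $u$-manifold which is a graph over a ball $|U|\le2$ has slope $O(\delta)$. A \emph{$u$-disc with center $z$} is a $u$-manifold through $z$ which in the chart $\Psi_z$ is a graph over $|U|\le1$. If $z'$ is close to $z$, then $\Psi_{z'}^{-1}\Psi_z$ is $C^1$-close to the identity. So a graph over the ball of radius $1$ or $2$ in one chart contains a graph over the ball of half that radius in the other.

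\begin{lemma}\label{la:shadow}
Let $D$ be a $u$-disc with center $(x,H)$. Then $\Phi_{t_0}D$ contains a $u$-disc with center $\Phi_{t_0}(x,H)$.

Let moreover $y=xe^U$ with $U\in\mf n_-$, $|U|\le\delta$, and let $t\le\delta^{-1/4}$ be a positive multiple of $t_0$. Then $\Phi_t$ maps a compact subset $D'\subset D$ onto a $u$-disc. For $z\in D'$ and $0\le s\le t$, the momentum of $\Phi_sz$ is $H+O(\delta t)$ and
\[
\dist\big(\Phi_sz,(ye^{sH},H)\big)\le C\big(\delta t^2+2^{-(t-s)/t_0}\big).
\]
\end{lemma}

\begin{proof}
Put $z_j=(ye^{jt_0H},H)$ and $J=t/t_0$. Up to $O(\delta)$ in $C^1$, the map $\Psi_{z_{j+1}}^{-1}\Phi_{t_0}\Psi_{z_j}$ is given by
\[
U\mapsto\Ad(e^{-t_0(H+\zeta)})U,\qquad e^Q\mapsto\exp\big(\Ad(e^{-t_0H})Q\big)e^{t_0\zeta},\qquad\zeta\mapsto\zeta .
\]
Consider a $u$-manifold which is a graph over $|U|\le\frac12$ with $(Q,\zeta)$ small. On it, the first component is $C^1$-close to a linear map which expands by at least $8$. So the image contains a graph over $|U|\le2$. The coordinates of a point and of its image satisfy
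\[
|\zeta_{j+1}|\le|\zeta_j|+C\delta,\qquad|Q_{j+1}|\le|Q_j|+C|\zeta_j|+C\delta,\qquad|U_j|\le\tfrac12|U_{j+1}|+C\delta .
\]
One such step with $y=x$, followed by a change of chart, proves the first claim.

In the chart $\Psi_{z_0}$, the disc $D$ contains a graph over $|U|\le\frac12$ with $(Q,\zeta)=O(\delta)$. By induction $\zeta_j=O(\delta t)$ and $Q_j=O(\delta t^2)$ for $j\le J$, so these coordinates stay small. After $J$ steps we have a graph over $|U|\le2$. It contains a $u$-disc centered at its point over $U=0$. Let $D'$ be the preimage of this disc. The third inequality gives $|U_j|\le C(2^{j-J}+\delta)$ along orbits from $D'$. Between multiples of $t_0$ the bounds change only by a constant factor.
\end{proof}

\subsection{Steering}
Write $|\cdot|_1$ for the norm of $g_1$. We call a $u$-disc \emph{normalized} if the $g$-lengths of the vectors it represents are within $\delta^{3/4}$ of $1$. Since the flow preserves $g$-lengths, discs obtained from a normalized disc are normalized.

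\begin{proposition}\label{prop:steer}
Let $H_0\in\Omega_h$, and let $D$ be a normalized $u$-disc whose center has momentum within $r/7$ of $H_0$. Let $\hat x\in\G\backslash G$ and $\hat H\in\mf a$ satisfy $|\hat H|_1=1$ and $|\hat H-H_0|\le r/8$. Then there are $t\le C\delta^{-1-\gamma}$ and a compact set $D'\subset D$ such that
\begin{enumerate}
\item $\Phi_tD'$ is a $u$-disc whose center has momentum within $\delta^{1/3}$ of $\hat H$;
\item during $[0,t]$, every orbit starting in $D'$ keeps its momentum within $r$ of $H_0$ and passes within $\delta^{1/3}$ of $(\hat x,\hat H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t_1$ be a multiple of $t_0$ of order $\log(1/\delta)$, so large that Lemma~\ref{la:reach} applies and $2^{-t_1/t_0}\le\delta$.

Suppose that we have a normalized $u$-disc with center $(x,H)$, where $\delta^{1/2}\le|H-\hat H|_1\le r/3$. Then $|H-H_0|\le r/2$. Put $H'=(\hat H-H)/|\hat H-H|$. The identity
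\[
2g_1(H,\hat H-H)=1-|H|_1^2-|\hat H-H|_1^2
\]
gives $|g_1(H,H')|\le C\delta^{1/4}+r/4$, and hence $|\ip H{H'}|\le\frac12$. Take $x_*,t_*$ from Lemma~\ref{la:excursion}. By Lemma~\ref{la:reach} there is $y=xe^U$ with $ye^{t_1H}=x_*e^Q$. Then $ye^{(t_1+s)H}$ stays within $\delta$ of $x_*e^{sH}$ for all $s\ge0$.

Let $t'\le2T$ be the first multiple of $t_0$ after $t_1+t_*$. Apply Lemma~\ref{la:shadow} with $y$ and $t'$, and let $H^+$ be the momentum of the center of the new disc. Then $|H^+-H|\le C\delta T$. By Lemma~\ref{la:drift},
\begin{align*}
g_1(H^+-H,H')&\ge\int_0^{t'}b_{H,H'}(ye^{sH})\,ds-C\delta-C\delta^2T^3\\
&\ge\delta^{1-\gamma/9}-C\delta\log(1/\delta)-C\delta^{2-3\gamma}\ge\delta .
\end{align*}
Therefore
\[
|H^+-\hat H|_1^2\le|H-\hat H|_1^2-2\delta|H-\hat H|+C\delta^{2-2\gamma}\le|H-\hat H|_1^2-\delta|H-\hat H|_1 .
\]
So the $g_1$-distance to $\hat H$ has dropped by at least $\delta/2$.

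Initially this distance is at most $r/3$. After at most $C/\delta$ repetitions it is below $\delta^{1/2}$. We then apply Lemma~\ref{la:reach} with target $\hat x$ and time $t_1$, followed by Lemma~\ref{la:shadow} with time $2t_1$. All remaining orbits pass within $C\delta^{1/2}$ of $(\hat x,\hat H)$. Let $D'$ be the preimage of the last disc.
\end{proof}

\subsection{Trapped geodesics}

\begin{proposition}\label{prop:null}
Let $H_0\in\Omega_h$. The $g$-unit vectors $v$ with $|\vartheta(\varphi_tv)-H_0|\le r/20$ for all $t\ge0$ form a set of Liouville measure zero.
\end{proposition}

\begin{proof}
The condition is invariant under scaling of $v$. It thus suffices to consider the set $\Lambda\subset G\times\mf a_+$ of points which represent such vectors with $g$-length within $\delta^{4/5}$ of $1$, and to show that it is null. This set is closed and forward invariant.

A $u$-disc centered in $\Lambda$ satisfies the hypotheses of Proposition~\ref{prop:steer}. Since $n\ge2$, we can choose $\hat H$ with direction at distance $r/10$ from $H_0$. The resulting set $D'$ is disjoint from $\Lambda$, and it is mapped onto a $u$-disc in time at most $C\delta^{-1-\gamma}$. So there is $c_\delta>0$ such that at least the proportion $c_\delta$ of every $u$-disc centered in $\Lambda$ lies outside $\Lambda$.

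Let $\mc L=x\exp(\mf n_-)\times\{H\}$, with volume $\mathrm m$, and let $E\subset\Lambda\cap\mc L$ be compact. By Fubini's theorem it is enough to show that $\mathrm m(E)=0$. By the first claim of Lemma~\ref{la:shadow}, each $z\in E$ has decreasing compact neighborhoods $D_j(z)\subset\mc L$ such that $\Phi_{jt_0}D_j(z)$ is a $u$-disc with center $\Phi_{jt_0}z$. For $i\le j$ the intrinsic diameter of $\Phi_{it_0}D_j(z)$ is at most $C2^{i-j}$. As the logarithm of the Jacobian of $\Phi_{t_0}$ is Lipschitz, $\Phi_{jt_0}$ has uniformly bounded distortion on $D_j(z)$. With forward invariance of $\Lambda$ this gives
\[
\mathrm m(D_j(z)\setminus\Lambda)\ge c\,c_\delta\,\mathrm m(D_j(z)).
\]
For each fixed $l$ it also gives $\mathrm m(D_{j-l}(z))\le C_l\,\mathrm m(D_j(z))$.

If $D_j(z')$ meets $D_j(z)$, then the image of their union under $\Phi_{(j-l)t_0}$ has intrinsic diameter at most $C2^{-l}$ and contains the center of $\Phi_{(j-l)t_0}D_{j-l}(z)$. So $D_j(z')\subset D_{j-l}(z)$ for a suitable fixed $l$. Choose a maximal pairwise disjoint family $D_j(z_i)$ with $z_i\in E$. Then the sets $D_{j-l}(z_i)$ cover $E$, and
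\[
\mathrm m(E)\le Cc_\delta^{-1}\sum_i\mathrm m(D_j(z_i)\setminus\Lambda)\le Cc_\delta^{-1}\,\mathrm m(E_j\setminus E),
\]
where $E_j$ is the $C2^{-j}$-neighborhood of $E$ in $\mc L$. The right hand side tends to $0$ as $j\to\infty$.
\end{proof}

\section{Main Theorem}

We now collect the results of Section~\ref{sec:flow} and derive Theorems~\ref{thm:diffusion} and~\ref{thm:integrals}.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,\frac1{10}]$. There is $k=k(G,\gamma)$ such that for every $\eps>0$ there are $r,C>0$ and a $C^k$-neighborhood $\mc V$ of $g_0$ with the following property. Let $g\in\mc V$ be not locally symmetric, write $\psi^*g=g_1+h$ as in Lemma~\ref{la:slice}, and put $\delta=\|h\|_{C^3}$. Then $\delta>0$, and there is a compact set $\Omega\subset S$ with $\sigma(\Omega)\ge1-\eps$ such that, for each $H_0\in\Omega$, the geodesic flow $\varphi_t$ of $\psi^*g$ satisfies the following.
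\begin{enumerate}
\item Let $v_1,v_2,\dots$ be unit vectors with $|\vartheta(v_i)-H_0|\le r/10$. Then there are a unit vector $v$ and times $t_i$ with
\[
0\le t_{i+1}-t_i\le C\delta^{-1-\gamma},\qquad\dist(\varphi_{t_i}v,v_i)\le C\delta^{1/3}.
\]
\item For almost every unit vector $v$ there is $t\ge0$ with $|\vartheta(\varphi_tv)-H_0|>r/20$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $k=\ell+4$ with $\ell$ as in Section~\ref{sec:flow}. If $h=0$, then $g$ is isometric to $g_1$ and hence locally symmetric. So $\delta>0$, and we put $\Omega=\Omega_h$. Part (2) is Proposition~\ref{prop:null}.

For (1), write $v_i=[x_i,H_i]$, so that $|H_i|_1=1+O(\delta)$. Start with the $u$-disc $\{(x_1e^U,H_1):|U|\le1\}$ and apply Proposition~\ref{prop:steer} successively with the targets $(x_i,H_i/|H_i|_1)$. This gives a decreasing sequence of non-empty compact subsets of the first disc. A common point represents a vector of length $1+O(\delta)$, and rescaling it gives $v$.
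\end{proof}

By Lemma~\ref{la:drift}, a drift of fixed size takes time at least $c/\delta$. So the exponent in (1) is optimal up to $\gamma$. From now on we take $\gamma=\frac1{10}$.

\begin{proof}[Proof of Theorem~\ref{thm:diffusion}]
Cover $\Omega$ by finitely many balls of radius $r/60$ centered in $\Omega$. By Theorem~\ref{thm:main}(2), the direction of almost every $\psi^*g$-unit vector $v$ with $\vartheta(v)\in\Omega$ changes by at least $r/30$. Under radial projection, the Liouville measures of $\psi^*g$ and $g_0$ are comparable. So by \eqref{eq:liouville} the vectors with $\vartheta(v)\notin\Omega$ have measure at most $C_0\eps$, with $C_0$ depending only on $g_0$. Finally, $d\psi$ conjugates the geodesic flows of $\psi^*g$ and $g$ and preserves Liouville measure. If $\mc V$ is small, it changes $\vartheta$ by less than $r/240$. This proves the theorem with $C_0\eps$ and $r/40$ in place of $\eps$ and $r$.
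\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrals}]
Suppose that (1) fails for metrics $g_j\to g_0$ which are not locally symmetric. We replace each $g_j$ by its pullback from Lemma~\ref{la:slice}. The homogeneous parts of a polynomial integral are integrals. After passing to a subsequence we thus have real integrals $I_j$, homogeneous of a fixed degree, which are not constant on the unit tangent bundle of $g_j$. We normalize them to have mean zero and maximum modulus $1$ there. In even degree this is done by subtracting a multiple of a power of $g_j(v,v)$, and in odd degree the mean vanishes already.

View $I_j$ as a symmetric tensor, and let $\mc D$ be the symmetrization of $\nabla$. The Killing equation for $g_j$ gives $\mc DI_j\to0$ uniformly. The operator $\mc D$ has injective symbol, so $I_j$ is bounded in $W^{1,p}$ for all $1<p<\infty$. A subsequence converges uniformly to a tensor $I$ with $\mc DI=0$. On $SY$ it has mean zero and maximum modulus $1$, and it is real analytic by elliptic regularity.

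Apply Theorem~\ref{thm:main}(1) to $g_j$ with $\eps=\frac12$ and some point $H_{0,j}$ of the corresponding set $\Omega$. We may assume that $H_{0,j}\to H_0$. Since $r$ does not depend on $j$, any two vectors in the open set $\{v\in SY:|\vartheta(v)-H_0|<r/20\}$ are limits of pairs of vectors lying on a common orbit of the geodesic flow of $g_j$. So $I$ is constant on this set, and by analyticity on $SY$. This contradicts the normalization and proves (1).

If an operator of order at most $m$ commutes with $\Delta_g$, then the real and imaginary parts of its principal symbol are polynomial integrals. By (1), subtracting a multiple of a power of $\Delta_g$ lowers its order. Part (2) follows by induction.
\end{proof}

\begin{remark}\label{rem:barrier}
Single level sets of $\mu$ can survive a perturbation. Let $G=G_1\times G_2$ with both factors of rank one, and split covectors as $\xi=\xi_1+\xi_2$. For $a,b>0$ put $I=a|\xi_1|^2-b|\xi_2|^2$, and consider the dual metric $|\xi|^2+fI$ with a small function $f$ on $Y$. Since $\{|\xi|^2+fI,I\}=\{f,I\}I$, the hypersurface $I=0$ is invariant, and no geodesic crosses it. The linearization of the scalar curvature in $f$ has non-zero principal symbol. So for suitable small $f$ the scalar curvature is not constant, and the metric is not locally symmetric. Hence Theorem~\ref{thm:main}(1) does not hold for all $H_0\in S$ in general. Irreducibility of $\G$ is needed too, as product metrics show.
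\end{remark}

\end{document}
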